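\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathcal E}
\def\A{\mathcal A_{nc}}
\def\T{\mathcal T}
\def\p{\partial}
\def\e{\varepsilon}
\def\O{\Omega}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Id}{Id}

\title[Non-existence of minimizers for the neo-Hookean energy]{Non-existence of minimizers for the neo-Hookean energy in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the three-dimensional neo-Hookean energy need not attain its infimum among orientation-preserving, almost everywhere injective deformations without cavitation. This holds for every volumetric term, however fast it blows up. The boundary datum is a smooth diffeomorphism of $\R^3$ and the domain is Lipschitz except along one cuspidal edge. On smooth domains we obtain the same conclusion after an arbitrarily small modification of the Dirichlet term, which preserves its convexity and acts only at arbitrarily large strains. We also give smooth data for which every minimizer of the relaxed energy of Barchiesi, Henao, Mora-Corral and Rodiac is singular. All these results rest on a sequence of admissible deformations whose Jacobians stay between two positive constants and whose weak limit has dipoles.
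\end{abstract}

\maketitle

\section{Introduction}

A compressible neo-Hookean body which occupies $\O\subset\R^3$ at rest and undergoes a deformation $u$ stores the energy
\begin{equation}\label{E}
E(u)=\int_\O |Du|^2+H(\det Du).
\end{equation}
Throughout the paper $H:(0,+\infty)\to[0,+\infty)$ is convex and
\begin{equation}\label{propH}
\lim_{t\to+\infty}\frac{H(t)}{t}=\lim_{t\to0}H(t)=+\infty .
\end{equation}
The integrand is polyconvex, but it grows too slowly for the existence theory of Ball \cite{Ball77}. Maps of finite energy can open cavities, and this can destroy lower semicontinuity \cite{BallMurat}. Cavitation is excluded by means of the surface energy of Henao and Mora-Corral \cite{HMC}. It is the supremum $\E(u)$, over test fields with $\|f\|_\infty\le1$, of
\[
\E_u(f)=\int \langle\cof Du(x),D_xf(x,u(x))\rangle+\det Du(x)\dive_yf(x,u(x))\,dx .
\]
To exclude cavitation at the boundary as well, one imposes $\E(u)=0$ across $\p\O$, as in \cite[Section 5]{HR} and \cite{BHMR1,BHMR2,BHMR3,BHMR4,Kalayanamit}. Given a bounded open set $\O$ and an orientation-preserving smooth diffeomorphism $g$ of $\R^3$, we therefore let
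\begin{multline*}
\A(\O):=\{u\in W^{1,2}_{\rm loc}(\R^3,\R^3);\ u=g\text{ a.e.\ in }\R^3\setminus\O,\ \det Du>0\text{ a.e.},\\
u\text{ is one-to-one a.e.},\ \E(u)=0\text{ in }\R^3\}.
\end{multline*}
In this definition, $\E(u)=0$ is equivalent to asking that $u$ be onto, up to a null set, with an inverse in $W^{1,1}_{\rm loc}$. It is also equivalent to condition (INV) of M\"uller--Spector and Conti--De Lellis \cite{MS,CDL} together with $\Det Du=\det Du$; see \cite[Lemma 2.1]{Kalayanamit}. With this convention on the boundary values, Problems 1 and 1' of Henao and Rodiac \cite{HR} both become:

\medskip
\noindent\textbf{Problem}: Minimize $E$ in $\A(\O)$.
\medskip

If $|Du|^2$ is replaced by $|Du|^p$ with $p>2$, or if a superlinear convex function of $|\cof Du|$ is added, the results of \cite{HMC} provide a minimizer for every bounded open set $\O$. For \eqref{E} the direct method breaks down. Conti and De Lellis \cite{CDL} found a sequence of bi-Lipschitz maps whose weak limit has a \emph{dipole}: a cavity opens at one point and is filled by matter coming from another.

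Several lines of work have addressed this obstruction. Henao and Rodiac \cite{HR} obtained minimizers among axisymmetric maps when $\O$ stays away from the axis. Dole\v zalov\'a, Hencl and Mal\'y \cite{DHMaly} proved that weak limits of \emph{homeomorphisms} satisfy (INV) if $(\det Du_n)^{-2}$ is bounded in $L^1$. For suitable $H$ this yields minimizers without dipoles in the weak closure of homeomorphisms \cite{DHMol,Kalayanamit}, and it suggested that a fast blow-up of $H$ might restore the compactness of $\A$ (cf.\ the introduction of \cite{BHMR3}). Barchiesi, Henao, Mora-Corral and Rodiac \cite{BHMR1,BHMR2,BHMR3} showed that
\begin{equation}\label{F}
F(u)=E(u)+2\|D^su^{-1}\|
\end{equation}
has a minimizer in a class $\mathcal B\supset\A$ of maps with $BV$ inverse. They proposed to solve the Problem by proving that such a minimizer lies in $\A$. More recently \cite{BHMR4} they exhibited a Lavrentiev gap between $\A$ and its weak closure, for $H$ of slow growth. None of these works decides the following question:
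\[
\text{Does }E\text{ always have a minimizer in }\A(\O)\,?
\]

Our main result is that it does not, whatever $H$ is.

\begin{theorem}\label{main}
For every convex $H$ satisfying \eqref{propH} there are a smooth diffeomorphism $g$ of $\R^3$ and a bounded connected open set $\O$ such that $E$ has no minimizer in $\A(\O)$. The boundary of $\O$ is locally the graph of a continuous function, and of a Lipschitz function except along one smooth arc.
\end{theorem}

The cusp can be traded for a small perturbation of the stored energy.

\begin{theorem}\label{smooth}
Let $H$ be as above, $0<\e\le1/2$ and $T_0>0$. There are a smooth bounded domain $\O$, a smooth diffeomorphism $g$ of $\R^3$ and $\Psi\in C^\infty([0,+\infty))$, with
\[
\Psi(t)=t^2\ \text{ for }t\le T_0,\qquad 2(1-\e)\le\Psi''\le2,
\]
such that $\int_\O\Psi(|Du|)+H(\det Du)$ has no minimizer in $\A(\O)$.
\end{theorem}

The material in Theorem \ref{smooth} is homogeneous, isotropic, frame-indifferent and polyconvex. Both theorems come from a loss of compactness that no choice of $H$ can prevent.

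\begin{theorem}\label{noncompact}
For every non-empty bounded open set $\O$ and every $g$ there are $C>0$ and a sequence $(u_n)_n$ in $\A(\O)$ such that
\[
C^{-1}\le\det Du_n\le C\ \text{ a.e.\ in }\O,\qquad u_n\rightharpoonup u\ \text{ in }W^{1,2}(\O,\R^3),\qquad \E(u)\ne0 .
\]
\end{theorem}

The same construction settles the regularity question of \cite{BHMR3} in the negative.

\begin{corollary}\label{relaxed}
For every $H$ as above there are a smooth bounded domain $\O$ and a smooth diffeomorphism $g$ such that $\min_{\mathcal B}F<\inf_{\A(\O)}E$. In particular no minimizer of $F$ belongs to $\A(\O)$.
\end{corollary}

\noindent\textbf{Remarks:} 1) We do not decide whether the unperturbed energy \eqref{E} always has a minimizer on a Lipschitz or smooth domain. Our proof gives no bound on the sharpness of the cusp.

2) The maps we construct are neither axisymmetric nor homeomorphisms. There is thus no conflict with \cite{HR,DHMaly,DHMol}.
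\medskip

We now describe the proofs. For Theorem \ref{noncompact} we open three parallel disc-shaped cracks, exchange the two cylinders between them, and collapse the lateral surface of the cylinders to a closed curve, so that the exchange causes no tearing. If the three cracks come from a single point, the inverse has no jump and the map is admissible. If they come from three distinct points, there are dipoles. One passes from the first situation to the second by concentrating energy along the axis. To keep the Jacobian bounded below, the closed curve is taken to be a snowflake. Pinching as a way of letting matter cross appears in \cite{AKM}, and our snowflake map is modelled on the quasiconformal constructions of \cite{DavidToro,Wu}.

We then use the limit map as boundary datum away from its singular set, an idea taken from \cite{BHMR4}. The resulting body surrounds a clamped piston pierced by a thin channel, and the least energy depends on the length of the channel. We bend the channel and give it a cuspidal cross-section. Variations which bend it further show that a minimizer pulls towards the cusp with a definite force. The walls of a sufficiently sharp cusp carry almost none of this force. Nor can it be transmitted by compression, because a thin sheet can wrinkle at no cost. This is the principle of tension-field theory \cite{Pipkin}, which we implement with a corrugation of Nash--Kuiper type \cite{Kuiper}. A definite amount of energy must therefore sit on the edge itself, which is impossible for a Sobolev map.

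Section 2 fixes the notation. Section 3 contains the proof of Theorem \ref{noncompact}, and Section 4 the construction of the boundary data. Theorem \ref{main} is proved in Section 5, and the two results on smooth domains in Section 6. An energy estimate in cylindrical coordinates is left to the Appendix.

\section{Notations and Definitions}

We write $x=(x_1,x_2,z)$ and denote by $(e_1,e_2,e_3)$ the canonical basis. Cylindrical coordinates are $(r,\theta,z)$ in the reference configuration and $(R,\theta,Z)$ in the target, and $O_z$ is the vertical axis. A map is axisymmetric if it preserves $\theta$ and commutes with rotations about $O_z$. For matrices, $\langle A,B\rangle=\tr(A^TB)$ and $|A|^2=\langle A,A\rangle$. We recall that $|(\cof A)\xi|\le\frac12|A|^2|\xi|$. The symmetric gradient of a vector field $Y$ is $e(Y)$. Smooth means $C^\infty$, and all diffeomorphisms preserve orientation. The constants $c,C>0$ may change from line to line.

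We shall use three standard facts.
\begin{itemize}
\item[(a)] If $u\in\A(U)$, then by the area formula preimages of null sets are null. Since $u$ is one-to-one a.e., it follows that $u(x)\in g(U)$ for a.e.\ $x\in U$. In particular $u$ is locally bounded and $\det Du$ is locally integrable. Also, $\A(U)\subset\A(U')$ if $U\subset U'$.
\item[(b)] The condition $\E(u)=0$ is invariant under composition with smooth diffeomorphisms on either side. On the right this is a change of variables. On the left, Piola's identity gives $\E_{L\circ u}(f)=\E_u(\tilde f)$ with $\tilde f(x,y)=(\cof DL(y))^Tf(x,L(y))$.
\item[(c)] Closed sets of zero $\mathcal H^2$ measure are removable for $W^{1,p}$. A continuous function which is $W^{1,p}$ on both sides of a smooth surface is $W^{1,p}$ across it.
\end{itemize}

\section{Lack of compactness with bounded Jacobians}

Let $h_1=-2$, $h_2=2$, $h_3=6$ and $P_j=h_je_3$. We set
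\begin{gather*}
\Delta_j=\{R\le1,\ Z=h_j\},\qquad \Delta=\Delta_1\cup\Delta_2\cup\Delta_3,\qquad \Sigma=\{R=1,\ -2\le Z\le6\},\\
U_1=\{R<1,\ -2<Z<2\},\qquad U_2=U_1+4e_3,\qquad \Gamma=\{te_3;\ -4\le t\le8\}.
\end{gather*}
The exchange map $X$ is defined by $X(y)=y+4e_3$ in $U_1$, $X(y)=y-4e_3$ in $U_2$ and $X(y)=y$ elsewhere. We begin with the map which collapses $\Sigma$.

\begin{lemma}\label{pinch}
There are $\alpha\in(0,\frac12)$ and a continuous map $\Pi:\R^3\to\R^3$, equal to the identity in $\{R\le\frac12\}$ and outside a bounded set, such that:
\begin{itemize}
\item[i)] $\Pi$ is constant on each vertical segment of $\Sigma$, and $\kappa:=\Pi(\Sigma)$ satisfies $\mathcal H^2(\kappa)=0$;
\item[ii)] $\Pi$ is a smooth diffeomorphism from $\R^3\setminus\Sigma$ onto $\R^3\setminus\kappa$;
\item[iii)] $c\le\det D\Pi\le C$ and $|D\Pi|\le C(1+\dist(\cdot,\Sigma)^{-\alpha})$ in $\R^3\setminus\Sigma$.
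\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: a self-embedding of a tube.} We use coordinates $(s,\xi)\in\R\times\R^2$ and let $\mathcal C=\{|\xi|\le1\}$. Parametrize the graph of $t\mapsto\e\sin2\pi t$ with constant speed $\ell>1$ by a curve $\mathbf c$ such that $\mathbf c(0)=0$ and $\mathbf c(s+1)=\mathbf c(s)+(1,0)$. Let $\mathbf n$ be its upward unit normal and write $\mathbf n'=-\varkappa\mathbf c'$. For small $\e$ we define on $\mathcal C$
\[
\Theta_0(s,\xi)=(\mathbf c(s)+t\,\mathbf n(s),\xi_2),\qquad\text{where }\ t-\tfrac12\varkappa(s)t^2=\xi_1
\]
and $t$ is the root close to $\xi_1$. Then $\det D\Theta_0=\ell$, the vectors $\p_{\xi_1}\Theta_0,\p_{\xi_2}\Theta_0$ are orthonormal on $\{\xi=0\}$, and $\Theta_0\to\Id$ in $C^1$ as $\e\to0$. Take a cut-off $\phi(\xi)$ equal to $1$ for $|\xi|\le\frac14$ and supported in $\{|\xi|<\frac12\}$. We fix $\e$ so small that $\Theta=\Id+\phi\,(\Theta_0-\Id)$ is a diffeomorphism of $\mathcal C$. It commutes with integer translations in $s$.

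For a large integer $q$ let
\[
\lambda=(q\ell)^{-1/2},\qquad f_0(s,\xi)=(s/q,\lambda\xi),\qquad f=\Theta\circ f_0:\mathcal C\to\mathcal C .
\]
We have $\det Df=q^{-2}$. The Lipschitz constant $L$ of $f$ satisfies $qL^2\to1/\ell<1$ as $q\to+\infty$. We can therefore fix $q$ such that $qL=q^\alpha$ with $0<\alpha<\frac12$.

\emph{Step 2: iteration.} Define
\[
\Theta_\infty=f^k\circ\Theta\circ f_0^{-k}\quad\text{in }\{\lambda^{k+1}<|\xi|\le\lambda^k\},\qquad k\ge0 .
\]
Since $\Theta=\Id$ for $|\xi|\ge\frac12$, the formulas for $k$ and $k+1$ agree when $\frac12\lambda^{k+1}\le|\xi|\le\lambda^{k+1}$. The $k$-th shell is mapped onto $f^k(\mathcal C)\setminus f^{k+1}(\mathcal C)$. Hence $\Theta_\infty$ is a smooth diffeomorphism from $\mathcal C\setminus\{\xi=0\}$ onto $\mathcal C\setminus\kappa_0$, where $\kappa_0=\bigcap_kf^k(\mathcal C)$, and it is the identity near $\p\mathcal C$.

Since $f^k(s+q^k,\xi)=f^k(s,\xi)+(1,0,0)$, the map $\Theta_\infty$ commutes with integer translations. From now on we take $s$ modulo $1$. Then $f^k(\mathcal C)$ is covered by $q^k$ sets of diameter at most $3L^k$, and $qL^2<1$ gives $\mathcal H^2(\kappa_0)=0$.

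Let $\lambda=q^{-\mu}$. Choose a smooth diffeomorphism $\omega:(0,\frac12]\to(0,1]$ with $\omega(d)=d^\mu$ near $0$ and $\omega(d)=d+\frac12$ near $\frac12$. For $d=|\xi|-\frac12\in(0,\frac12]$ put $\Pi_1(s,\xi)=\Theta_\infty(s,\omega(d)\xi/|\xi|)$. If $k$ is large and $q^{-k-1}<d\le q^{-k}$, then
\[
\Pi_1(s,\xi)=f^k\circ\Theta\big(q^ks,(q^kd)^\mu\xi/|\xi|\big).
\]
The innermost map has gradient at most $Cq^k$ and Jacobian comparable to $q^{2k}$. Consequently
\[
c\le\det D\Pi_1\le C,\qquad |D\Pi_1|\le C(qL)^k\le Cd^{-\alpha}.
\]
As $d^{-\alpha}$ is integrable, $\Pi_1$ extends continuously to $\{d=0\}$. Its derivative with respect to the argument of $\xi$ is at most $CL^k$, so the boundary values depend only on $s$. They fill $\kappa_0$, because $\kappa_0$ has empty interior.

\emph{Step 3: from $\Sigma$ to a solid torus.} In the meridian half-plane use the complex coordinate $\eta=(Z-2)/40+i(R-1)$, in which $\Sigma$ is the segment $[-a,a]$ with $a=\frac1{10}$. The M\"obius map $\eta\mapsto(\eta-a)/(\eta+a)$ sends the complement of this segment in the Riemann sphere to $\{|\arg|<\pi\}$, and the complement of $\{|\eta|\le a\}$ to $\{|\arg|<\frac\pi2\}$. Conjugate by it the map $te^{i\vartheta}\mapsto te^{i\psi(\vartheta)}$, where $\psi:[-\pi,\pi]\to[-\frac\pi2,\frac\pi2]$ is a smooth diffeomorphism equal to the identity on $[-1,1]$.

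The resulting map is the identity for $|\eta|\ge3a$. By rotation it defines a smooth diffeomorphism $\Pi_2$ from $\R^3\setminus\Sigma$ onto $\{|\eta|>a\}$, with $D\Pi_2$ and $(D\Pi_2)^{-1}$ bounded. In particular the distance from $\Pi_2(y)$ to $\{|\eta|\le a\}$ is comparable to $\dist(y,\Sigma)$. Identify $\{|\eta|\le2a\}$ with $\mathcal C/\mathbb Z$ through $s=\theta/2\pi$, $\xi=\eta/2a$, and extend $\Pi_1$ by the identity outside this solid torus. The continuous extension $\Pi$ of $\Pi_1\circ\Pi_2$ has the required properties.
\end{proof}

Next we open the three cracks. In the following lemma $n$ is a large integer or $n=\infty$, and the constants do not depend on $n$.

\begin{lemma}\label{cracks}
There are axisymmetric, locally bi-Lipschitz homeomorphisms $w_n$ from $\R^3\setminus O_z$ onto $\R^3\setminus(O_z\cup\Delta)$ with the following properties.
\begin{itemize}
\item[i)] $c\le\det Dw_n\le C$ and $|w_n-\Id|\le C$, and $w_\infty$ is a smooth diffeomorphism.
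\item[ii)] $w_n^{-1}$ extends continuously to $\R^3$. For finite $n$ it maps $\Delta$ to $P_2$. The map $V:=w_\infty^{-1}$ sends $\Delta_j$ to $P_j$, and $\R^3\setminus\Delta$ homeomorphically onto $\R^3\setminus\{P_1,P_2,P_3\}$.
\item[iii)] $w_n=w_\infty$ outside $\{r\le1/n,\ -4\le z\le8\}$. The map $w_\infty$ is the identity near $O_z\setminus\Gamma$ and in $\{r\le2,\ |z|\le\frac12\}$, and it preserves each of the sets $\{z<-\frac12\}$, $\{|z|<\frac12\}$, $\{z>\frac12\}$.
\item[iv)] For every bounded set $A$,
\[
\sup_n\int_A\big(1+|R\circ w_n-1|^{-2\alpha}\big)|Dw_n|^2<+\infty .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We compose three changes of variables $(r,z)\mapsto(\rho,\zeta)\mapsto(R,\zeta)\mapsto(R,Z)$. The first stretches points of the axis into segments, the second opens the segments into double cones, and the third flattens the cones. Let $I_j=[h_j-1,h_j+1]$.

\emph{First map.} Choose smooth non-decreasing functions $k_0,k$, both equal to the identity outside $(-4,8)$, such that $k_0=2$ on $[-3,7]$, $k=h_j$ on $I_j$, $k'>0$ outside $\bigcup I_j$, and $k$ is the identity on $[-\frac12,\frac12]$. Let $\chi_\infty$ be smooth and non-decreasing, with $\chi_\infty(r)=r$ on $[0,\frac12]$ and $\chi_\infty=1$ on $[1,+\infty)$. For finite $n$ let
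\[
\lambda=n^{-4},\qquad\chi_n(r)=\max\{\chi_\infty(r),\min(r/\lambda,\lambda/r)\},
\]
and for $n=\infty$ let $\lambda=0$. We define
\[
z_n(r,\zeta)=\chi_n(r)\zeta+(1-\chi_n(r))\begin{cases}k_0(\zeta)&\text{if }r<\lambda,\\ k(\zeta)&\text{if }r\ge\lambda,\end{cases}
\qquad\sigma_n(r,\zeta)=\int_0^r2t\,\p_\zeta z_n(t,\zeta)\,dt .
\]
For finite $n$ there is no jump at $r=\lambda$, since $\chi_n(\lambda)=1$. Moreover $\chi_n\le\p_\zeta z_n\le C$. For $r\ge n^{-2}$ we have $z_n=z_\infty$ and $\sigma_n-\sigma_\infty=\omega_n(\zeta)$, with $|\omega_n|+|\omega_n'|\le Cn^{-4}$. Let $\vartheta$ be smooth, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,+\infty)$. The first map is given implicitly by
\begin{equation}\label{first}
z=z_n(r,\zeta),\qquad\rho^2=\sigma_n(r,\zeta)-\vartheta(nr)\omega_n(\zeta),
\end{equation}
the last term being absent for $n=\infty$. Its three-dimensional Jacobian is
\[
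\frac{\p_r(\rho^2)}{2r\,\p_\zeta z_n}=1+O(1/n).
\]
Thus $z$ increases with $\zeta$ for fixed $r$, and $\rho$ increases from $0$ to $+\infty$ with $r$ for fixed $\zeta$. Hence \eqref{first} defines a locally bi-Lipschitz homeomorphism of the open half-plane, which is smooth for $n=\infty$.

\emph{Second map.} Let $\tau(\zeta)=\sum_j(1-|\zeta-h_j|)^+$, and let $\tau_t$ be its convolution with a standard even mollifier supported in $(-t,t)$. We have $0\le\tau_t\le1$, $|\p_t\tau_t|\le1$ and $|\p_\zeta\tau_t|\le1$. Put
\begin{equation}\label{second}
R^2=\rho^2+\tau_{\rho^2/8}(\zeta)^2 .
\end{equation}
Then $\p(R^2)/\p(\rho^2)\in[\frac34,\frac54]$, and this quantity is the three-dimensional Jacobian. So \eqref{second} is a smooth diffeomorphism from $\{\rho>0\}$ onto $\{R>\tau(\zeta)\}$, with $|\p_\rho R|+|\p_\zeta R|\le C$.

\emph{Third map.} Let $b_t(R)$ be the mollification at scale $t$ of the function $(1-R)^+$ on $\R^2$, with a radial kernel. Take $\psi\in C_c^\infty((-\frac32,\frac32),[0,1])$ with $\psi(0)=1$ and $|\psi'|\le\frac34$, and put
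\begin{equation}\label{third}
\zeta=Z+\sum_j\sgn(Z-h_j)\,\psi(Z-h_j)\,b_{|Z-h_j|/8}(R).
\end{equation}
The right-hand side is smooth outside $\Delta$, with $|\p_Z\zeta-1|\le\frac78$ and $|\p_R\zeta|\le1$. Across $\Delta_j$ it jumps from $h_j-(1-R)$ to $h_j+(1-R)$. Hence \eqref{third} is a diffeomorphism from $\R^3\setminus\Delta$ onto the complement of the double cones $\{|\zeta-h_j|\le1-R\}$, whose differential and inverse differential are bounded. The third map is its inverse.

Properties i) and iii) can be read off these formulas. If $(R,Z)$ approaches $O_z\cup\Delta$, then $\frac34\rho^2\le R^2-\tau(\zeta)^2\to0$, so $r\to0$. Therefore $z-k_0(\zeta)\to0$ for finite $n$, and $z-k(\zeta)\to0$ for $n=\infty$. When $(R,Z)$ approaches $\Delta_j$, the variable $\zeta$ approaches $I_j$. On the rest of the axis, $Z\mapsto k(\zeta)$ is an increasing bijection of $\R\setminus\{h_1,h_2,h_3\}$. This gives ii). Property iv) is proved in the Appendix.
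\end{proof}

We now define
\[
u_n=\Pi\circ X\circ w_n,\qquad v_0=|\Pi(U_1)|>0 .
\]

\begin{proposition}\label{sequence}
The maps $u_n$ are one-to-one a.e., satisfy $c\le\det Du_n\le C$, and converge weakly to $u_\infty$ in $W^{1,2}_{\rm loc}$. For finite $n$ we have $\E(u_n)=0$. If $\varphi\in C_c^\infty(\R^3)$ satisfies $\varphi(P_1)=1$ and $\varphi(P_2)=\varphi(P_3)=0$, then
\begin{equation}\label{defect}
\int_{\R^3}\varphi\det Du_\infty+\tfrac13u_\infty\cdot(\cof Du_\infty)\nabla\varphi=-v_0 .
\end{equation}
\end{proposition}

\begin{proof}
Since $\Pi$ is constant on the vertical segments of $\Sigma$, the map $\Pi\circ X$ is continuous in $\R^3\setminus\Delta$. It is smooth there outside $\Sigma$, with gradient at most $C(1+|R-1|^{-\alpha})$. By (c) it belongs to $W^{1,2}_{\rm loc}(\R^3\setminus\Delta)$. Thus $u_n\in W^{1,2}_{\rm loc}(\R^3\setminus O_z)$. Lemma \ref{cracks} iv) and the removability of the axis show that $(u_n)_n$ is bounded in $W^{1,2}_{\rm loc}(\R^3)$. The convergence follows from Lemma \ref{cracks} iii), and the bounds on the Jacobian from the chain rule.

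The map $u_n$ is a locally bi-Lipschitz bijection between two open sets of full measure, its image being $\R^3\setminus(O_z\cup\Pi(\Delta))$. Changing variables, the integral of $|Du_n^{-1}|$ over a bounded part of this image equals the integral of $|\cof Du_n|$ over a bounded set, so it is finite. For finite $n$, the inverse tends to $P_2$ on both sides of the smooth surface $\Pi(\Delta)\setminus\kappa$. As $\mathcal H^2(\kappa\cup O_z)=0$, fact (c) gives $u_n^{-1}\in W^{1,1}_{\rm loc}(\R^3)$. For every test field $f$ we then have
\[
\E_{u_n}(f)=\int_{\R^3}\dive\big[f(u_n^{-1}(y),y)\big]\,dy=0 .
\]

The limits of $u_\infty^{-1}$ from below and from above are $(P_1,P_2)$ on $\Pi(\Delta_1)$, $(P_3,P_1)$ on $\Pi(\Delta_2)$ and $(P_2,P_3)$ on $\Pi(\Delta_3)$. Hence the compactly supported function $\tilde\varphi=\varphi\circ u_\infty^{-1}+\mathbf 1_{\Pi(U_1)}$ has no jump, and it belongs to $W^{1,1}(\R^3)$ by the same argument. After a change of variables the left-hand side of \eqref{defect} equals
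\[
\int_{\R^3}\dive\big(\tfrac13\tilde\varphi(y)y\big)\,dy-|\Pi(U_1)|=-v_0 .\qedhere
\]
\end{proof}

It remains to match $u_\infty$ with a diffeomorphism. Let
\[
Y=\overline{U_1\cup U_2}\cup\Gamma,\qquad U_1'=U_1\setminus\{R=0,\ |Z|\ge\tfrac12\},\qquad K_\infty=V(Y\setminus U_1').
\]
By Lemma \ref{cracks}, the compact set $K_\infty$ contains $\Gamma\cap\{|z|\ge\frac12\}$ and satisfies
\begin{equation}\label{Kinfty}
K_\infty\cap\{|z|<\tfrac12\}=\{r=1,\ |z|<\tfrac12\},\qquad|K_\infty\cap\{z<\tfrac12\}|=0 .
\end{equation}
Outside $K_\infty$ the map $u_\infty$ is a smooth embedding, and
\begin{equation}\label{translation}
u_\infty(x)=x+4e_3\quad\text{in }\{r\le\tfrac12,\ |z|\le\tfrac12\}.
\end{equation}

\begin{lemma}\label{datum}
Every neighborhood of $K_\infty$ contains a compact connected set $K\supset K_\infty$ such that $u_\infty$ agrees outside $K$ with a smooth diffeomorphism of $\R^3$.
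\end{lemma}

\begin{proof}
The compact set $Y$ is star-shaped with respect to its interior point $P_2$, and the open set $U_1'$ is star-shaped with respect to $0$. We approximate their radial functions by smooth ones, from above and from below respectively. This gives smooth closed balls $D$ and $D'$, with $Y\subset\operatorname{int}D$ and $D'\subset U_1'$, such that $K=V(D\setminus\operatorname{int}D')$ lies in the given neighborhood.

We use three classical facts: a smooth sphere in $\R^3$ bounds a smooth ball (Alexander's theorem, \cite[Theorem 1.1]{Hatcher}); every diffeomorphism of $\mathbb S^2$ extends to the ball \cite{Smale}; and two orientation-preserving embeddings of a closed ball in a connected open subset of $\R^3$ differ by a compactly supported diffeomorphism of that set \cite{Palais}.

The map $u_\infty$ sends the closed exterior of the smooth sphere $V(\p D)$ diffeomorphically onto that of $\Pi(\p D)$. By the first two facts and the uniqueness of collars, this restriction extends to a diffeomorphism of $\R^3$. Both the extension and $u_\infty$ embed the ball $V(D')$ in the interior of $\Pi(D)$. By the third fact we can correct the extension so that the two agree on $V(D')$.
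\end{proof}

\begin{proof}[Proof of Theorem \ref{noncompact}]
Let $g_0$ be a diffeomorphism given by Lemma \ref{datum}. The maps $g_0^{-1}\circ u_n$ are the identity outside a fixed ball. Conjugate them by a similarity which takes this ball into $\O$, and compose with $g$ on the left. The conclusion follows from (b) and Proposition \ref{sequence}, since \eqref{defect} shows that $\E(u_\infty)\ne0$.
\end{proof}

\section{Construction of the boundary data}

Fix an open ball $B$ which contains $K_\infty$ and $\{r\le2,\ -4\le z\le8\}$. From now on all domains lie in $B$ and \emph{all energies are integrated over $B$}. On each $\A(U)$ this changes the energy by a constant. We let
\[
m(U)=\inf_{\A(U)}E,\qquad Q=\{r<\tfrac12,\ |z|<\tfrac38\}.
\]
Note that $m$ is finite and non-increasing in $U$.

\begin{proposition}\label{data}
There are a smooth diffeomorphism $g$, a compact connected set $K$, an open set $N\subset B$, constants $E_0,\nu,c_0>0$, and a function $\beta\in C_c^\infty((-\frac14,\frac14),[0,\frac18])$ which is the square of a smooth function, such that, with
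\[
\gamma_t=\{(t\beta(z),0,z);\ |z|\le\tfrac12\},\qquad0\le t\le1,
\]
the following hold.
\begin{itemize}
\item[i)] $K\cap\overline Q=\emptyset$, $\pm\frac12e_3\in K$, $K\cup\gamma_1\subset N$, and $g$ is a translation in $Q$.
\item[ii)] If $U$ is open and $K\cup\gamma_0\subset U\subset B$, then $m(U)\le E_0$.
\item[iii)] If $U$ is open, $K\subset U\subset B$ and $|U\setminus K|<\nu$, then every $u\in\A(U)$ with $E(u)\le E_0+1$ satisfies
\[
\int_{U\setminus N}|Du|^2\ge c_0 .
\]
\end{itemize}
\end{proposition}

\begin{proof}
With $c,C$ as in Proposition \ref{sequence}, let
\[
E_0=1+\sup_n\int_B|Du_n|^2+|B|\max_{[c/2,2C]}H .
\]
Let $M$ be such that $\R^3\setminus u_\infty(\R^3\setminus B)\subset\{|y|\le M\}$, and put $\Lambda=3M(E_0+1)/v_0$. We choose $\beta$ with total variation larger than $\Lambda$.

We first corrugate the cylinder in \eqref{Kinfty}. Take cut-offs $\phi_1\in C_c^\infty((-1,1))$ with $\phi_1(0)=1$ and $\phi_2\in C_c^\infty((-\frac14,\frac14))$ with $\phi_2=1$ on $[-\frac18,\frac18]$. Consider
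\[
\Xi(r,\theta,z)=\Big(r+\e\,\phi_1\Big(\frac{r-1}{\sqrt\e}\Big)\phi_2(z)\sin\frac{8\Lambda z}{\e},\ \theta,\ z\Big).
\]
For small $\e$ this is a diffeomorphism. As $\e\to0$, the matrices $D\Xi$ and $(D\Xi)^{-1}$ stay bounded and $\det D\Xi\to1$ uniformly. The measure of $\{\Xi\ne\Id\}$ tends to $0$, and $u_n=u_\infty$ on this set. We can therefore fix $\e$ so that $E(u_n\circ\Xi^{-1})\le E_0$ for all $n$, and so that the meridian of $\Xi(\{r=1,\ |z|<\frac14\})$ is longer than $\Lambda$. We replace $u_n$, $u_\infty$, $K_\infty$ by $u_n\circ\Xi^{-1}$, $u_\infty\circ\Xi^{-1}$, $\Xi(K_\infty)$, keeping the same names. Lemma \ref{datum}, formulas \eqref{defect} and \eqref{translation}, and the second part of \eqref{Kinfty} remain valid.

In the slab $\{|z|<\frac12\}$, the set $K_\infty\cup\gamma_1$ consists of a smooth surface and a smooth curve, which are disjoint. Near each of them let $\varphi$ be a function of the arclength coordinate of the nearest point, measured along the meridian for the surface. We take it to decrease from $1$ to $0$ within $\{|z|<\frac14\}$, with slope at most $2/\Lambda$. Extend it by $1$ and $0$ near the lower and upper parts of $K_\infty$, and multiply by a cut-off. We obtain $\varphi\in C_c^\infty(\R^3,[0,1])$ with $\varphi(P_1)=1$ and $\varphi=0$ in $\{z\ge\frac12\}$, such that
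\[
N:=\{x\in B;\ |\nabla\varphi(x)|<3/\Lambda\}\supset K_\infty\cup\gamma_1 .
\]

By \eqref{propH}, the Jacobians of maps with energy at most $E_0+1$ are equi-integrable. Hence there is $\nu>0$ such that, for all such maps $u$ and all $A\subset B$ with $|A|<2\nu$,
\begin{equation}\label{small}
\int_A\det Du+\tfrac13|u_\infty|\,|(\cof Du_\infty)\nabla\varphi|\le\frac{v_0}2 .
\end{equation}
Lemma \ref{datum} provides $K\subset N\setminus\overline Q$ with $|K\cap\{z<\frac12\}|<\nu$, and a diffeomorphism $g$ equal to $u_\infty$ outside $K$. This gives i). If $U$ is as in ii), then $U\supset\Gamma$. Thus $u_n\in\A(U)$ for large $n$, and ii) follows.

Let $U$ and $u$ be as in iii). By (a), $|u|\le M$ a.e.\ in $U$. Testing $\E(u)=0$ with $\frac13\varphi(x)y$, cut off for large $|y|$, gives
\[
\int_{\R^3}\varphi\det Du+\tfrac13u\cdot(\cof Du)\nabla\varphi=0 .
\]
We subtract \eqref{defect}. The two integrands agree a.e.\ outside $U\cap\{z<\frac12\}$, a set of measure less than $2\nu$. By \eqref{small},
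\[
\frac{v_0}2\le\frac M6\int_U|Du|^2|\nabla\varphi|\le\frac{M(E_0+1)}{2\Lambda}+\frac M6\|\nabla\varphi\|_\infty\int_{U\setminus N}|Du|^2 .
\]
The first term on the right equals $v_0/6$. This proves iii).
\end{proof}

\section{Proof of Theorem \ref{main}}

We keep the data of Proposition \ref{data}. All our variations move the reference and the deformed configurations together and preserve volume. They leave the term $\int H(\det Du)$ unchanged, which is why no further assumption on $H$ is needed.

For $u\in\A(U)$ of finite energy we define a symmetric matrix field $T_u\in L^1(Q)$ by
\[
\int_Q\langle T_u,G\rangle=\int_B\langle G\circ g^{-1}\circ u,\,DuDu^T\rangle-\langle G,\,Du^TDu\rangle
\]
for all bounded Borel matrix fields $G$ vanishing outside $Q$. The right-hand side does define an integrable function, because preimages of null sets are null. We have $\|T_u\|_{L^1}\le2E(u)$, and $T_u=0$ a.e.\ in $Q\setminus U$.

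\begin{lemma}\label{conjugation}
Let $\Phi$ be a smooth diffeomorphism equal to the identity outside a compact subset of $Q$. Assume that $\det D\Phi=1$ and $|D\Phi^TD\Phi-I|\le\delta\le\frac12$ in $U$. If $u\in\A(U)$ has finite energy, then
\[
m(\Phi(U))\le E(u)+\int_{Q}\langle T_u,D\Phi^TD\Phi-I\rangle+C\delta^2E(u).
\]
In particular $m(\Phi(U))\le(1+C\delta)\,m(U)$.
\end{lemma}

\begin{proof}
By (b), $\tilde u=g\circ\Phi\circ g^{-1}\circ u\circ\Phi^{-1}$ belongs to $\A(\Phi(U))$. For a.e.\ $x\in U$ the point $y=g^{-1}(u(x))$ lies in $U$. Since $g$ is a translation in $Q$,
\[
D\tilde u(\Phi(x))=D\Phi(y)\,Du(x)\,D\Phi(x)^{-1}.
\]
Its determinant is $\det Du(x)$. With $\mathbf C=D\Phi^TD\Phi$, its squared norm is
\[
\tr\big(\mathbf C(y)\,Du(x)\,\mathbf C(x)^{-1}Du(x)^T\big).
\]
The energies of $g$ in $B\setminus U$ and in $B\setminus\Phi(U)$ are equal, because these sets agree outside $Q$, have the same measure, and $Dg$ is constant in $Q$. It remains to change variables and to expand the trace around $\mathbf C=I$.
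\end{proof}

We now introduce the domains. To a small smooth connected neighborhood of $K$ we attach two thin smooth rods along the axis, with flat tips in the planes $z=\pm\frac14$, and we round off the junctions. For a small $a\in(0,\frac18]$ we obtain a smooth domain $\O_0$ such that
\[
K\cup\{r<a,\ \tfrac14<|z|\le\tfrac12\}\subset\O_0\subset N,\qquad\O_0\cap\{r<\tfrac12,\ |z|\le\tfrac14\}=\emptyset,\qquad|\O_0\setminus K|<\tfrac\nu2 .
\]
A \emph{section} is an open set $S\subset\R^2$ compactly contained in the disc of center $0$ and radius $a/2$. We join the two tips by a channel of section $S$ along $\gamma_t$:
\[
\O(S,t)=\O_0\cup\{x;\ |z|\le\tfrac14,\ (x_1-t\beta(z),x_2)\in S\}.
\]
This set is open. We take $a$ so small that $\O(S,1)\subset N$ and $|\O(S,1)\setminus K|<\nu$ for all sections. For a compact subset $A$ of the open disc of radius $a/2$ let
\[
\mu(A,t)=\sup\{m(\O(S,t));\ S\text{ is a section containing }A\}.
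\]
Finally let $d_0=a/4$ and $J=[0,d_0]\times\{0\}$.

By Proposition \ref{data}, $\mu(J,0)\le E_0$ and $\mu(J,1)\ge E_0+1$. Let $\phi(r)$ be a cut-off equal to $1$ for $r\le\frac14$ and supported in $\{r<\frac12\}$. For small $|h|$, the diffeomorphism
\begin{equation}\label{shear}
x\mapsto x+h\beta(z)\phi(r)e_1
\end{equation}
maps $\O(S,t)$ onto $\O(S,t+h)$ and has Jacobian $1$ in $\O(S,t)$. By Lemma \ref{conjugation}, $t\mapsto\mu(J,t)$ is finite and continuous on $[0,1]$. Let $t_0$ be a minimum point of $\mu(J,t)-t/2$. Then $t_0<1$ and
\begin{equation}\label{slope}
\mu(J,t_0+h)\ge\mu(J,t_0)+h/2\qquad\text{for }0\le h\le1-t_0 .
\end{equation}

From now on we write $\O(S)=\O(S,t_0)$, $\mu(A)=\mu(A,t_0)$ and
\[
s=x_1-t_0\beta(z).
\]
Let $\mathcal P$ be the plane $\{x_2=0\}$ and $\mathcal F=\{0\le s\le d_0,\ |z|\le\frac14\}\subset\mathcal P$. A field $G$ of symmetric $2\times2$ matrices on $\mathcal P$ is regarded as a $3\times3$ field, independent of $x_2$, with $Ge_2=0$. We set
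\[
\T_u(G)=\int_Q\langle T_u,\,G-(\tr G)\,e_2\otimes e_2\rangle .
\]
The next proposition says that the content of a thin channel resists further bending.

\begin{proposition}\label{tension}
There is a section $S\supset J$ such that every $u\in\A(\O(S))$ with $E(u)\le\mu(J)$ satisfies $\T_u(e(\beta e_1))\ge\frac18$.
\end{proposition}

\begin{proof}
Given a small $h>0$, choose $S\supset J$ with $m(\O(S,t_0+h))\ge\mu(J,t_0+h)-h^2$. In the channel, the map $\Phi$ defined by \eqref{shear} satisfies $D\Phi^TD\Phi-I=2h\,e(\beta e_1)+O(h^2)$, and $e(\beta e_1)$ is trace-free. Lemma \ref{conjugation} and \eqref{slope} give
\[
\mu(J)+h/2-h^2\le\mu(J)+2h\,\T_u(e(\beta e_1))+Ch^2,
\]
with $C$ independent of $h$, $S$ and $u$. It suffices to fix $h$ small enough.
\end{proof}

On the other hand, a thin part of the channel can neither absorb a force nor sustain compression.

\begin{proposition}\label{thin}
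Let $A$ be a compact, possibly empty, subset of the open disc of radius $a/2$. Let $W$ be a compact subset of $\mathcal P\cap\{|s|<a,\ |z|<\frac14\}$ such that $\max_Ws$ is smaller than the first coordinate of every point of $A$. Assume that either
\begin{itemize}
\item[1)] $G=e(Y)$, where $Y$ is a smooth vector field on $\mathcal P$, supported in $W$, whose flow maps $\mathcal F$ into itself for positive times; or
\item[2)] $G=b^2\,\nabla s\otimes\nabla s$, where $b$ is a smooth function on $\mathcal P$ supported in $W$.
\end{itemize}
Then for every $\e>0$ there is a section $S\supset A\cup J$ such that every $u\in\A(\O(S))$ with $E(u)\le\mu(A\cup J)$ satisfies $\T_u(G)\ge-\e$.
\end{proposition}

\begin{proof}
Let $h>0$ be small; the constants $C$ below do not depend on $h$. Choose a section $S'\supset A\cup J$ with $m(\O(S'))\ge\mu(A\cup J)-h^2$.

\emph{Step 1.} We find a smooth $\iota:\mathcal P\to\R^3$, equal to the identity outside $W$, such that
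\begin{equation}\label{iota}
\iota(\mathcal F)\subset\O(S'),\qquad\|\iota-\Id\|_{C^1}\le C\sqrt h,\qquad|D\iota^TD\iota-I-2hG|\le Ch^2 .
\end{equation}
In case 1) we take the flow of $Y$ at time $h$. In case 2) we take the corrugation
\[
\iota=\Id+\frac{2\sqrt h}\lambda\,b\sin(\lambda s)\,e_2-\frac h{2\lambda}\,b^2\sin(2\lambda s)\,\nabla s .
\]
Since $4\cos^2(\lambda s)-2\cos(2\lambda s)=2$, we have $D\iota^TD\iota=I+2hG+O(h^2+1/\lambda)$. Moreover $\iota\to\Id$ uniformly as $\lambda\to+\infty$. Hence \eqref{iota} holds for large $\lambda$.

\emph{Step 2.} We extend $\iota$ to a diffeomorphism. Write $x=p+x_2e_2$ with $p\in\mathcal P$. Let $\mathbf n(p)$ be the unit normal to $\iota(\mathcal P)$ which is close to $e_2$, and let $j(p,t)$ be the Jacobian of $p+te_2\mapsto\iota(p)+t\mathbf n(p)$. For small $|x_2|$ define
\[
\Phi_0(x)=\iota(p)+t\,\mathbf n(p),\qquad\text{where }\int_0^tj(p,t')\,dt'=x_2 .
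\]
Then $\det D\Phi_0=1$, and on $\mathcal P$
\begin{align*}
D\Phi_0^TD\Phi_0&=D\iota^TD\iota+\det(D\iota^TD\iota)^{-1}e_2\otimes e_2\\
&=I+2h\big(G-(\tr G)e_2\otimes e_2\big)+O(h^2).
\end{align*}
Take $\phi\in C_c^\infty((-1,1))$ equal to $1$ near $0$, and set
\[
\Phi_1(x)=x+\phi(4x_2)(\iota(p)-p),\qquad\Phi=\Phi_1+\phi(x_2/\eta)(\Phi_0-\Phi_1).
\]
On $\mathcal P$ we have $\Phi_0=\Phi_1$ and $|D\Phi_0-D\Phi_1|\le C\sqrt h$. So for small $\eta$ we get $|D\Phi-I|\le C\sqrt h$ everywhere, and $\Phi$ is a diffeomorphism. It equals $\Phi_0$ near $\mathcal P$. It is the identity outside $\{p\in W,\ |x_2|\le\frac14\}$, which is a compact subset of $Q\setminus\O_0$.

\emph{Step 3.} Let $S\subset S'$ be a small neighborhood of $A\cup J$. Each point of $\O(S)$ then lies either outside the compact set just mentioned or very close to $\mathcal F$. If $S$ is small enough, we thus have $\Phi(\O(S))\subset\O(S')$, and in $\O(S)$
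\[
\det D\Phi=1,\qquad\big|D\Phi^TD\Phi-I-2h\big(G-(\tr G)e_2\otimes e_2\big)\mathbf 1_Q\big|\le Ch^2 .
\]
For $u$ as in the statement, Lemma \ref{conjugation} gives
\[
\mu(A\cup J)-h^2\le m(\O(S'))\le\mu(A\cup J)+2h\,\T_u(G)+Ch^2 .
\]
Hence $\T_u(G)\ge-Ch$, and we fix $h\le\e/C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the test fields.} Let $d_k=4^{-k}d_0$ and $\e_k=2^{-k-5}$. Take $\chi_0\in C_c^\infty((-a,a),[0,1])$ equal to $1$ on $[-\frac a2,\frac a2]$. For $k\ge1$ take $p_k\in C_c^\infty((d_k/2,d_k))$ with $\int p_k^2=1$, and let $\chi_k(s)=\chi_0(s)\int_s^{\infty}p_k^2$. On $\mathcal P$ we define
\[
Y_0=\chi_0(s)\beta e_1,\qquad Y_k=\chi_k(s)\,\frac{\beta\,\nabla s}{|\nabla s|^2},\qquad G_k=p_k(s)^2\,\frac{\beta\,\nabla s\otimes\nabla s}{|\nabla s|^2}\qquad(k\ge1).
\]
For every $k\ge0$ we have $(Y_{k+1}-Y_k)\cdot\nabla s=(\chi_{k+1}-\chi_k)\beta$, which is non-positive and vanishes near $\{s=0\}$. So the flow of $Y_{k+1}-Y_k$ maps $\mathcal F$ into itself for positive times. The field $G_k$ is of type 2), because $\beta$ is a square. For $k\ge1$, both $Y_{k+1}-Y_k$ and $G_k$ are supported in $\{s\le d_k\}$, and
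\begin{equation}\label{remainder}
|e(Y_k)+G_k|\le C\,\mathbf 1_{\{s\le d_k\}}\quad\text{in }\{s\ge0\},
\end{equation}
with $C$ independent of $k$.

\emph{Step 2: the domain.} Given positive numbers $\eta_j$ with $\sum_{j\ge1}\eta_j<1$, let $A_0=\emptyset$ and
\begin{align*}
A_k&=\Big\{(s,x_2);\ 2d_k\le s\le d_0+\sum_{j=1}^k\eta_j,\ \ |x_2|\le\sum_{j=1}^k\eta_j(s-2d_j)^+\Big\},\\
S&=\Big\{(s,x_2);\ 0<s<d_0+\sum_{j\ge1}\eta_j,\ \ |x_2|<\omega(s)\Big\},\qquad\omega(s)=\sum_{j\ge1}\eta_j(s-2d_j)^+ .
\end{align*}
Each $A_k$ is a compact subset of $S$, and $S$ lies within distance $3\sum_{j>k}\eta_j$ of $A_k\cup J$.

We choose the $\eta_j$ inductively. Once $\eta_1,\dots,\eta_k$ are fixed, apply Proposition \ref{thin} with $A=A_k$ and $\e=\e_k$ to $e(Y_{k+1}-Y_k)$, and also to $G_k$ if $k\ge1$. If $k=0$, apply Proposition \ref{tension} as well. Let $S_k\supset A_k\cup J$ be the intersection of the two sections obtained. We require $\sum_{j>k}\eta_j$ to be so small that $S\subset S_k$. Only finitely many such requirements constrain each $\eta_j$, so they can all be met. We set $\O=\O(S)$.

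The set $\O$ is open and connected. The function $\omega$ is Lipschitz and strictly increasing on $[0,+\infty)$, so $S$ is a Lipschitz domain except for a cusp at the origin. Near the ends of the channel, $\O$ is the union of a half-space and a vertical cylinder over $S$. Thus $\p\O$ is Lipschitz away from the arc $\gamma_{t_0}\cap\{|z|\le\frac14\}$. Near an interior point of this arc, $\O=\{x_1>t_0\beta(z)+\omega^{-1}(|x_2|)\}$. Near its endpoints, $\O=\{\pm z>\frac14\}\cup\{x_1>\omega^{-1}(|x_2|)\}$, which is the epigraph of a continuous function in the direction $e_1\pm e_3$.

\emph{Step 3: an upper bound.} We claim that
\begin{equation}\label{upper}
m(\O)\le\mu(A_k\cup J)\qquad\text{for all }k\ge0 .
\end{equation}
For small $h>0$ the set $S^h=S-(h,0)$ is a section containing $A_k\cup J$, so that $m(\O(S^h))\le\mu(A_k\cup J)$. Let $\psi=x_2\,\phi_1(s,x_2)\,\phi_2(z)$. Here the cut-off $\phi_1$ equals $1$ in the disc of radius $a/2$ and is supported in the open disc of radius $a$, while $\phi_2$ equals $1$ on $[-\frac14,\frac14]$ and is supported in $(-\frac38,\frac38)$. The field $(\p_2\psi,-\p_1\psi,0)$ is divergence-free and supported in $Q$. Its flow preserves $\O_0$, and at time $h$ it maps $\O(S^h)$ onto $\O$. By Lemma \ref{conjugation}, $m(\O)\le(1+Ch)\mu(A_k\cup J)$. Letting $h\to0$ gives \eqref{upper}.

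\emph{Step 4: conclusion.} Suppose that $u$ minimizes $E$ in $\A(\O)$. For every $k$ we have $u\in\A(\O(S_k))$, and $E(u)\le\mu(A_k\cup J)$ by \eqref{upper}. Since $Y_0=\beta e_1$ in the channel, the choice of $S_k$ yields
\[
\T_u(e(Y_0))\ge\tfrac18,\qquad\T_u(e(Y_{k+1}))\ge\T_u(e(Y_k))-\e_k,\qquad\T_u(G_{k+1})\ge-\e_{k+1}
\]
for all $k\ge0$. As $\sum_{k\ge0}\e_k=\frac1{16}$, we deduce from \eqref{remainder} that
\[
\frac1{16}\le\T_u\big(e(Y_k)+G_k\big)\le C\int_{Q\cap\{0<s\le d_k\}}|T_u|\qquad\text{for all }k\ge1 .
\]
The right-hand side tends to $0$, because $T_u\in L^1(Q)$. This contradiction completes the proof.
\end{proof}

\section{The case of smooth domains}

We use again the data of Proposition \ref{data}. Concentration will now be rewarded by the stored energy instead of the geometry.

\begin{proof}[Proof of Theorem \ref{smooth}]
Let $\psi$ be a smooth function on $[0,+\infty)$ which vanishes on $[0,1]$, with $\psi''$ non-decreasing and equal to $2$ on $[2,+\infty)$. The functions $\psi_T(t)=T^2\psi(t/T)$ are non-negative and non-increasing in $T$, and
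\begin{equation}\label{psi}
t^2-4Tt\le\psi_T(t)\le t^2\,\mathbf 1_{\{t>T\}} .
\end{equation}
We put $I_T(u)=\int_B\psi_T(|Du|)$.

Let $\mu_0\le E_0$ be the supremum of $m(U)$ over the open neighborhoods $U\subset B$ of $K\cup\gamma_0$. Choose a smooth connected neighborhood $\O$ with $m(\O)>\mu_0-\e c_0$. Take neighborhoods $O_j\subset\O$ decreasing to $K\cup\gamma_0$, and maps $v_j\in\A(O_j)\subset\A(\O)$ with $E(v_j)\le\mu_0+1/j$. We have $|O_j\setminus N|\le|O_j\setminus K|\to0$. Proposition \ref{data} iii) and \eqref{psi} give $\liminf_jI_T(v_j)\ge c_0$ for every $T$. With all infima taken over $\A(\O)$, it follows that
\begin{equation}\label{gap}
\inf(E-\e I_T)\le\mu_0-\e c_0<\inf E\qquad\text{for every }T>0 .
\end{equation}

Let $\e_k=2^{-k}\e$. Given $T_1,T_2,\dots$ with $T_{k+1}\ge T_k+1$ for $k\ge0$, define
\[
\mathcal G_k=E-\sum_{j=1}^k\e_jI_{T_j},\qquad L_k(t)=\lim_{T\to+\infty}\inf(\mathcal G_k-tI_T)\quad(0\le t\le\e_k),\qquad\ell_k=L_k(\e_k).
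\]
The limit is monotone. The function $L_k$ is concave, being a limit of infima of affine functions, and $L_k(0)=\inf\mathcal G_k$. Since $I_T\le I_{T_{k+1}}$ for large $T$, we also have $\ell_{k+1}\le\ell_k$.

We choose the $T_k$ so that, for some $c>0$,
\begin{equation}\label{induction}
\inf\mathcal G_k>\ell_k+c\,\e_k\qquad\text{for all }k\ge0 .
\end{equation}
For $k=0$ this follows from \eqref{gap}, which fixes $c$. If it holds for $k$, concavity gives
\[
L_k(\e_{k+1})\ge\tfrac12(\inf\mathcal G_k+\ell_k)>\ell_k+c\,\e_{k+1}.
\]
For $T_{k+1}$ large enough we thus have $\inf\mathcal G_{k+1}>\ell_k+c\,\e_{k+1}\ge\ell_{k+1}+c\,\e_{k+1}$.

Let $\Psi(t)=t^2-\sum_{j\ge1}\e_j\psi_{T_j}(t)$. The sum is locally finite, and $\Psi$ has the properties listed in the theorem. The corresponding energy $\mathcal G$ satisfies
\[
\mathcal G_k-\e_kI_{T_{k+1}}\le\mathcal G\le\mathcal G_k .
\]
Moreover $\mathcal G_j-\e_jI_T\ge(1-\e)E\ge\frac12I_T$, so that $\mathcal G_j\le(1+2\e_j)(\mathcal G_j-\e_jI_T)$. Hence $\inf\mathcal G\le(1+2\e_j)\ell_j$. Letting $j\to+\infty$, we find $\inf\mathcal G\le\ell_k$ for all $k$. If $u$ were a minimizer of $\mathcal G$, then \eqref{induction} would give
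\[
\ell_k+c\,\e_k-\e_kI_{T_{k+1}}(u)\le\mathcal G(u)\le\ell_k ,
\]
that is, $I_{T_{k+1}}(u)\ge c$ for all $k$. By \eqref{psi} this contradicts $Du\in L^2(B)$.
\end{proof}

For Corollary \ref{relaxed} we recall the setting of \cite{BHMR3}. Given a smooth domain $\O$ compactly contained in $B$, the class $\mathcal B=\mathcal B(\O)$ consists of the maps $u\in W^{1,2}(B,\R^3)$ of finite energy which equal $g$ outside $\O$, are one-to-one a.e.\ with $\det Du\ne0$ a.e., have geometric image $g(B)$ up to a null set, and satisfy $u^{-1}\in BV(g(B),\R^3)$. On this class $H$ is evaluated at $|\det Du|$. It contains the maps of finite energy in $\A(\O)$, and for these $F=E$. By \cite[Theorem 1.1]{BHMR3}, every sequence in $\mathcal B$ with bounded $F$ has a subsequence converging weakly in $W^{1,2}$ to a map in $\mathcal B$, and $F$ is lower semicontinuous along it.

\begin{proof}[Proof of Corollary \ref{relaxed}]
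Let $\O$ be a smooth domain with $K\subset\O\subset\subset N$ and $|\O\setminus K|<\nu$. By Proposition \ref{data} iii), $m(\O)\ge E_0+1$. The maps $u_n$ in the proof of that proposition have energy at most $E_0$ and belong to $\A(B')$, where $B'$ is a ball slightly smaller than $B$. By the result just quoted, $u_\infty\in\mathcal B(B')$ and $F(u_\infty)\le E_0$. Since $u_\infty=g$ outside $K$, we have $u_\infty\in\mathcal B(\O)$. Therefore $\min_{\mathcal B(\O)}F\le E_0<m(\O)$.
\end{proof}

\section*{Appendix}

We prove Lemma \ref{cracks} iv). Since $|z-\zeta|\le C$, we may work in a region $\{r\le L,\ |\zeta|\le L\}$. We use $(r,\zeta)$ as coordinates and denote partial derivatives in these coordinates by subscripts, while $\nabla$ is the gradient in $x$. The volume element is $2\pi r z_\zeta\,dr\,d\zeta$. The definitions of $\chi_n$ and \eqref{first} give, uniformly in $n$,
\begin{gather*}
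cr\le\chi_n\le z_\zeta\le C,\qquad r|z_r|\le C\chi_n,\qquad\int_0^L\frac{\chi_n}r\,dr\le C,\\
cr^3\le\rho^2\le Cr^2,\qquad|(\rho^2)_r|\le Cr,\qquad|(\rho^2)_\zeta|\le Cr^2 .
\end{gather*}
In particular $|\rho_r|\le Cr^{-1/2}$ and $|\rho_\zeta|\le C$. For $\zeta\in I_j$ we have $z_\zeta=\chi_n$, and $\rho$ does not depend on $\zeta$.

The bounds on the second and third maps yield
\[
|Dw_n|^2\le C\Big(|\nabla\zeta|^2+|\nabla\rho|^2+\frac{R^2}{r^2}\Big),
\]
where
\[
|\nabla\zeta|^2=\frac{1+z_r^2}{z_\zeta^2},\qquad|\nabla\rho|^2\le\frac Cr+C|\nabla\zeta|^2,\qquad\frac{R^2}{r^2}\le C+C\frac{\tau(\zeta)^2}{r^2}.
\]
Since $z_\zeta=\chi_n$ wherever $\tau(\zeta)\ne0$, we obtain
\[
r\,z_\zeta\,|Dw_n|^2\le C\Big(1+\frac r{\chi_n}+\frac{\chi_n}r\Big)\le C\Big(1+\frac{\chi_n}r\Big).
\]
The right-hand side depends only on $r$, and its integral over $(0,L)$ is bounded.

Fix $r_0>0$ such that $\rho\le\frac14$ for $r\le r_0$, and take $n>1/r_0$. In $\{r\ge r_0\}$ the map $w_n=w_\infty$ is a smooth diffeomorphism, and the integral in iv) is finite there because $2\alpha<1$. It is therefore enough to check that
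\[
\int_{-L}^L|R-1|^{-2\alpha}\,d\zeta\le C\qquad\text{for every }r\le r_0 .
\]
If $|\zeta-h_j|\ge\frac12$ for all $j$, then $R^2\le\frac12$ by \eqref{second}. On $\{|\zeta-h_j|<\frac12\}$ the number $t=\rho^2/8$ is constant, and $|R-1|\ge\frac13|R^2-1|$. For $t\le|\zeta-h_j|<\frac12$ we have $R^2=\rho^2+(1-|\zeta-h_j|)^2$. This is monotone on each side of $h_j$, with derivative at least $1$ in modulus, so the contribution of this range is bounded. For $|\zeta-h_j|<t$ we have $R^2-1\ge8t+(1-2t)^2-1\ge4t$, and the contribution is at most $Ct^{1-2\alpha}\le C$. This proves iv).

\end{document}
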